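\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\parskip\smallskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\def\P{\mathbb P}\def\E{\mathbb E}\def\Z{\mathbb Z}\def\R{\mathbb R}
\def\ind{\mathbf 1}\def\e{\varepsilon}
\def\fh{\mathfrak h}\def\fg{\mathfrak g}
\def\cL{\mathcal L}\def\cV{\mathcal V}\def\cU{\mathcal U}\def\cD{\mathcal D}
\DeclareMathOperator{\len}{len}

\begin{document}
\title{Weak Bottlenecks Lower the Current of\\ Finite Range Exclusion Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An arbitrarily weak slow bond lowers the maximal current of TASEP. The proof uses last passage percolation, and Liggett asked what happens for other exclusion processes with positive drift, which have no such representation. We show that in every irreducible finite range exclusion process on $\Z$ with positive drift, local defects of arbitrarily small total strength lower the maximal current. The defects are smooth bottlenecks of large width $w$ and depth of order $1/w$. The loss of current is at least $(\Lambda/4-o(1))/w$, where $\Lambda>0$ is a pinning energy of the directed landscape and does not depend on the jump kernel. Consequently no invariant measure has asymptotic density near $\frac12$. On the way we prove convergence to the directed landscape in a potential, by a comparison principle for monotone rates and analytic continuation in the rates.
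\end{abstract}

\section{Introduction}
In an exclusion process on $\Z$, a particle at $x$ jumps to $y$ at rate $p(y-x)$ if $y$ is vacant. The Bernoulli measures $\nu_\rho$ are invariant \cite{Lig76}. When $p$ has drift one they carry current $\rho(1-\rho)$, so the maximal current is $\frac14$. All these processes are expected to belong to the KPZ universality class, but exact formulae are available only for nearest neighbour jumps, that is, for TASEP and ASEP.

Janowsky and Lebowitz \cite{JL1,JL2} asked whether an arbitrarily weak local defect lowers the maximal current. For TASEP with a slow bond, Basu, Sidoravicius and Sly \cite{BSS14} proved that it does. Basu, Sarkar and Sly \cite{BSS17} then constructed the invariant measures conjectured in \cite{Lig99}. They also recorded Liggett's question of whether similar results hold for other translation invariant exclusion systems with positive drift, and explained that their polymer methods do not reach it.

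In this paper we prove that defects of arbitrarily small total strength lower the current for every irreducible finite range kernel with positive drift. Our defects are finitely supported, but they are spread over many sites, and the number of sites needed depends on the strength. We do not settle the case of a single slow bond for a general kernel.

\subsection{Formal Definitions and Main Result}
Fix $p:\Z\setminus\{0\}\to[0,\infty)$, supported in $[-R,R]$, with $\sum np(n)=1$. We assume that $p$ is irreducible: for every $n\ne0$, either $n$ or $-n$ is a sum of elements of the support of $p$. For bounded rates $c$ of range $R$ set
\[
L_c=\sum_{x,y}c(x,y)L_{xy},\qquad L_{xy}f(\eta)=\eta(x)(1-\eta(y))\big(f(\eta^{xy})-f(\eta)\big),
\]
where $\eta^{xy}$ is $\eta$ with the values at $x,y$ exchanged. The \emph{flux} of $c$ is
\[
b_c(x)=\sum_{u\le x<v}\big(c(u,v)-c(v,u)\big).
\]
It equals $1$ for the homogeneous rates $p(y-x)$. Write $\Delta$ for the discrete Laplacian.

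\begin{definition}\label{d:b}
Let $V\ge0$ be continuous and supported in $[-\frac12,\frac12]$. Rates $c_w$, indexed by large integers $w$, form a \emph{bottleneck with profile $V$} if
\begin{enumerate}
\item[(i)] $\frac12p(y-x)\le c_w(x,y)\le2p(y-x)$, and $c_w(x,y)=p(y-x)$ unless $x,y\in[-w,w]$;
\item[(ii)] $d=1-b_{c_w}$ is nonnegative, $\sup|\Delta d|=O(w^{-3})$, and $\sup_x|w\,d(x)-V(x/2w)|\to0$.
\end{enumerate}
\end{definition}

For the basic example, take $\varphi\ge0$ in $C^2_c(-1,1)$ and multiply the rate of each forward jump from $x$ by $1-\varphi(x/w)/w$. Then $V(x)=\varphi(2x)\sum_{n>0}np(n)$. The total change in the rates, $\sum_{x,y}|c_w(x,y)-p(y-x)|$, tends to $\sum_{n>0}p(n)\int\varphi$, which can be as small as we please.

Let $J_w$ be the asymptotic current through the origin under $c_w$, started from the step initial condition $\ind_{(-\infty,0]}$. It exists by subadditivity, and no initial condition gives a larger current; see Lemma \ref{l:cone}.

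\begin{maintheorem}\label{t:main}
For every kernel $p$ as above and every bottleneck with profile $V\not\equiv0$,
\[
\liminf_{w\to\infty}\,w\Big(\frac14-J_w\Big)\ \ge\ \frac{\Lambda(V)}4\ >\ 0 .
\]
The constant $\Lambda(V)$ is defined in \eqref{e:Lambda} and depends only on $V$.
\end{maintheorem}

Thus for every $\e>0$ one can lower the maximal current by decreasing finitely many rates by a total amount less than $\e$. An invariant measure carries the same current through every bond, and this current is at most $J_w$. This gives an analogue of part (c) of Liggett's question \cite[p.~307]{Lig99}, which was answered for TASEP in \cite{BSS17}.

\begin{corollary}
Let $0<\Lambda'<\Lambda(V)$ and let $w$ be large. If the translates of an invariant measure for $c_w$ converge to $\nu_\rho$ at $\infty$ or at $-\infty$, then $(\rho-\frac12)^2\ge\Lambda'/4w$.
\end{corollary}

\subsection{Background}
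Bounds on the current of TASEP with a slow bond were obtained in \cite{JL2,Sep}. A line defect is marginal for KPZ scaling, and its effect was predicted to have an essential singularity at zero strength \cite{PS,CLST}. Sarkar, Sly and Zhang \cite{SSZ} proved that it is smaller than every power of the strength.

Our bottlenecks are marginal in the same sense. Their strength $\sum_xd(x)$, which is $1-r$ for a slow bond of rate $r$ in TASEP, is unchanged by KPZ scaling. Hydrodynamics does not decide the question, because a stretch of $w$ sites can carry an excess current of order $1/w$, and for small $V$ this is more than the slowdown takes away.

Without a defect, convergence to the KPZ fixed point was proved for TASEP in \cite{MQR}; for ASEP see \cite{QS,ACH}. Quastel and Sarkar \cite{QS} introduced a comparison of finite range exclusion with TASEP through the strong sector condition \cite{Var}. Building on this, Dauvergne and Zhang \cite{DZ} obtained the directed landscape for a class of processes that perturb TASEP. We also use a sector estimate, but we do not use these convergence results for non-integrable models.

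\subsection{Exclusion Processes and the Directed Landscape}
A height function satisfies $h(x)-h(x-1)=2\eta(x)-1$ and $h(0)\in2\Z$. A jump from $x$ to $y>x$ lowers it by $2$ on $[x,y-1]$, and the reverse jump raises it. Unless stated otherwise $h(0,0)=0$. We interpolate linearly and rescale:
\[
\fh(t,x)=w^{-1/2}\big(h(2w^{3/2}t,\,2wx)+w^{3/2}t\big).
\]
Let $\cL(x,s;y,t)$ be the directed landscape \cite{DOV}, and $\len(\gamma)$ the length of a path in it. Define
\begin{equation}\label{e:Lambda}
\cL^V(x,s;y,t)=\sup_{\gamma(s)=x,\,\gamma(t)=y}\Big(\len(\gamma)+\int_s^tV(\gamma(r))\,dr\Big),\qquad
\Lambda(V)=\lim_{t\to\infty}\frac{\E\cL^V(0,0;0,t)}t .
\end{equation}
By superadditivity the limit exists and equals the supremum over $t$.

For $\theta_-+\theta_+>0$, the \emph{tent measure} $\pi$ is the product measure with density $\rho_-=\frac12+\frac{\theta_-}{4\sqrt w}$ on $x\le0$ and density $\rho_+=\frac12-\frac{\theta_+}{4\sqrt w}$ on $x>0$. Its mean profile is $\ell(x)=\theta_-x$ for $x\le0$ and $\ell(x)=-\theta_+x$ for $x\ge0$. The rescaled profile converges to $\fh_0=\ell+B$, where $B$ is a two-sided Brownian motion of variance $2$, taken independent of $\cL$. Put
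\[
\fh^V(t,y)=\sup_x\big(\fh_0(x)+\cL^V(x,0;y,t)\big).
\]

\begin{maintheorem}\label{t:limit}
For every bottleneck there is $C_*<\infty$, equal to $0$ if $d\equiv0$, with the following property. If $\theta_-+\theta_+>C_*T$, then under the rates $c_w$ and started from $\pi$, the field $\fh$ converges to $\fh^V$ in finite dimensional distributions on $[0,T]\times\R$.
\end{maintheorem}

\subsection{The Inputs from Integrable Probability}
The landscape is continuous and has independent increments in time. Its law is invariant under translations, $1{:}2{:}3$ scaling and rotation by a half turn \cite{DOV}. We also need the following facts.

\begin{theorem}[{\cite[Corollary 10.7]{DOV}, \cite[Theorem 1.1, Sections 2 and 3]{DSV}}]\label{t:DL}\
\begin{enumerate}
\item[(i)] There is a random $\mathcal C$ with all moments finite such that for all $u=(x,s;y,t)$,
\[
\Big|\cL(u)+\frac{(x-y)^2}{t-s}\Big|\le\mathcal C(t-s)^{1/3}\log^{4/3}\Big(\frac{2(\|u\|+2)^{3/2}}{t-s}\Big)\log^{2/3}(\|u\|+2).
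\]
\item[(ii)] Almost surely, geodesics between rational points are unique, and geodesics with strictly ordered endpoints are weakly ordered. Geodesics with converging endpoints converge uniformly, along a subsequence, to a geodesic. If their endpoints are rational, they eventually coincide with the limit on any compact interval of interior times.
\item[(iii)] Let $\gamma$ be the geodesic from $(0,0)$ to $(0,1)$ and let $t_\e\in[\frac14,\frac34]$. Centre the slab $\R\times[t_\e,t_\e+\e^3]$ at the maximizer of $\cL(0,0;x,t_\e)+\cL(x,t_\e+\e^3;0,1)$, and rescale it to unit duration. As $\e\to0$, the resulting landscape and piece of $\gamma$ converge in law to $(\cL,\Gamma)$. Here $\Gamma$ is a geodesic whose endpoints maximize
\[
B(x)-B(y)+\cL(x,0;y,1)-\mathsf R(x)-\mathsf R(y),
\]
for independent $\cL$, two-sided Brownian motion $B$ and two-sided Bessel-$3$ process $\mathsf R$.
\end{enumerate}
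\end{theorem}

\begin{theorem}[\cite{ACH,ACG}]\label{t:ASEP}
Fix $\kappa\ge0$ and consider ASEP with right rate $1+\kappa$ and left rate $\kappa$.
\begin{enumerate}
\item[(i)] Suppose that $|\fh(0,x)|\le C(1+|x|)$ and that $\fh(0,\cdot)$ converges locally uniformly to a continuous $g$. Then $\fh(t,y)$ converges in finite dimensional distributions to $\sup_x(g(x)+\cL(x,0;y,t))$. This holds jointly for finitely many initial conditions under the basic coupling.
\item[(ii)] From the step initial condition, for $s\ge2$, $|x|\le s/2$ and $k\ge0$,
\[
\P\big(h(s,x)\le-\tfrac s2-\tfrac{x^2}{2s}-ks^{1/3}\big)\le Ce^{-k/C}.
\]
\end{enumerate}
\end{theorem}
Part (ii) is the tail that \cite{ACG} deduces from the corresponding tail of TASEP, through an identity of Borodin and Olshanski \cite{BO}. For a general kernel we use only the hydrodynamic limit from the step initial condition \cite{AV,Rez}: for $|\alpha|<1$,
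\begin{equation}\label{e:hydro}
h(s,\alpha s)/s\to-(1+\alpha^2)/2\quad\text{in probability.}
\end{equation}

\subsection{Outline of the Proofs}
We show $\Lambda(V)>0$ by adding up the gains from detours of a geodesic at many scales. This is the mechanism discovered in \cite{BSS14}, carried out here in the scaling limit.

Theorem \ref{t:limit} is first proved for ASEP by a Trotter formula. Next we treat rates that decrease with the length of the jump. For these, densities that are increasing in the height function stay increasing, a property familiar from the censoring inequality \cite{PW}. It follows that certain Laplace transforms increase when long jumps are replaced by short ones, and decrease when stirring is added. The process is therefore squeezed between TASEP and a heavily stirred process, and the latter is close to ASEP. An $L^2$ estimate shows that expectations are bounded analytic functions of the rates, and Vitali's theorem then removes the monotonicity assumption.

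Theorem \ref{t:main} concerns infinite time at fixed $w$, so it needs a further argument. We restart the process at regular times from an exact tent measure, built from two stationary processes, and show that each round gains in expectation.

\subsection{Notations and the Basic Coupling}
The constant $C$ may change between lines and does not depend on $w$. Processes are run with Poisson clocks attached to ordered pairs of sites, and share these clocks unless we say otherwise. This coupling preserves the sitewise order of configurations. Information travels farther than $Cs+k$ in time $s$ with probability at most $Ce^{-k}$; we refer to this as the \emph{light cone}.

For nearest neighbour rates the coupling also preserves the order of height functions, and hence contracts their uniform distance. For longer jumps this fails, but a special case survives.

\begin{lemma}\label{l:cone}
Suppose that initially $h'-h$ is nondecreasing to the left of $x_0$, nonincreasing to its right, and nonpositive at $x_0$. Then $h'\le h$ at all times.
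\end{lemma}
\begin{proof}
We may assume $h'(x_0)=h(x_0)$. Let $h''$ start from $h'$ on the left of $x_0$ and from $h$ on the right. The sitewise order is preserved, so $h''-h$ stays nondecreasing. It vanishes far to the right, so it is nonpositive. In the same way $h'\le h''$.
\end{proof}
In particular, every process dominates the process restarted from the wedge $h(x_0)-|x-x_0|$. Kingman's theorem then shows that $h(t,0)/t\to-2J_w$ in $L^1$ from the step initial condition.

We shall often use the function
\begin{equation}\label{e:U}
U(h)=\sum_xd(x)\big(\eta(x)-\eta(x+1)\big)=-\frac12\sum_x\Delta d(x)\,h(x)=U_+(h)-U_-(h).
\end{equation}
Here $U_\pm$ are linear forms with nonnegative coefficients, and both have the same total mass $O(w^{-2})$.

\subsection{Organization of the Paper}
Section \ref{s:pin} proves that $\Lambda(V)>0$. Section \ref{s:asep} treats ASEP, Section \ref{s:an} establishes analyticity, and Section \ref{s:gen} proves Theorem \ref{t:limit}. Theorem \ref{t:main} is proved in Section \ref{s:cur}. Three technical lemmas are proved in the Appendix.

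\section{Pinning in the Directed Landscape}\label{s:pin}
Throughout this section $a=\int V>0$.

\begin{proposition}\label{p:pin}
$\Lambda(V)>0$.
\end{proposition}

Call a geodesic $\gamma$ on $[0,1]$ \emph{$M$-good} if $|\gamma|\le M$ and the following holds. There are a path $\gamma'$ with the same endpoints, and an open interval $I\subset[-M,M]$ at distance at least $1/M$ from the range of $\gamma$, such that
\begin{equation}\label{e:good}
a\,\mathrm{Leb}\{t:\gamma'(t)\in I\}-|I|\big(\len(\gamma)-\len(\gamma')\big)\ge1/M .
\end{equation}

\begin{lemma}\label{l:detour}
There are $r,M>0$ such that, with positive probability, all geodesics from $(-r,r)\times\{0\}$ to $(-r,r)\times\{1\}$ are $M$-good.
\end{lemma}
\begin{proof}
For rational $u$ let $\gamma_u$ be the geodesic from $(u,0)$ to $(u,1)$, and let $Q(u)=\max\gamma_u$. Then $Q$ is nondecreasing, and $Q(u)\to-\infty$ as $u\to-\infty$ by translation invariance. Since $\gamma_0$ is not constant \cite{DSV}, symmetry gives $Q(0)>0$ with positive probability. Work on this event and let $u_*=\inf\{u:Q(u)=Q(0)\}\le0$.

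Taking limits from the two sides gives geodesics $\gamma^-\le\gamma^+$ from $(u_*,0)$ to $(u_*,1)$, with $\max\gamma^+=Q(0)$. If also $\max\gamma^-=Q(0)$, this maximum would be attained at an interior time. Theorem \ref{t:DL}(ii) would then give $Q(u)=Q(0)$ for some $u<u_*$, a contradiction. So during some $[t_1,t_2]\subset(0,1)$, the path $\gamma^+$ stays in a bounded open interval $I$ with $\inf I>\max\gamma^-$.

Let $x,y<u_*$. Every geodesic $\gamma$ from $(x,0)$ to $(y,1)$ lies weakly to the left of $\gamma^-$. Let $\gamma'$ follow $\gamma^+$ on $[t_1,t_2]$ and be joined to $(x,0)$ and $(y,1)$ by geodesics. By continuity of $\cL$, $\len(\gamma)-\len(\gamma')\to0$ as $x,y\uparrow u_*$. Hence for some integer $M$ and some rational interval, all geodesics with both endpoints in that interval are $M$-good. One of these countably many choices has positive probability, and we translate it to the origin.
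\end{proof}

\begin{proof}[Proof of Proposition \ref{p:pin}]
In Theorem \ref{t:DL}(iii), condition on $B$ and $\cL$. By part (i) and the modulus of continuity of $B$,
\[
B(x)-B(y)+\cL(x,0;y,1)\le C'(1+|x|+|y|)^{1/4}
\]
for some finite $C'$. For every $C''$, with positive probability $\mathsf R(x)\ge C''|x|^{1/4}$ for all $|x|\ge r$. So both endpoints of $\Gamma$ lie in $(-r,r)$ with positive conditional probability.

Let $\gamma$ be the geodesic from $(0,0)$ to $(0,1)$. Call a slab of duration $\e^3$ good if the rescaled piece of $\gamma$ is $M$-good. The centring is independent of the slab, so the rescaled landscape has exactly the law of $\cL$. We may therefore approximate the indicator of the event in Lemma \ref{l:detour} in $L^1$ by continuous functions and pass to the limit. It follows that for some $p_0>0$ and all small $\e$, every such slab with times in $[\frac14,\frac34]$ is good with probability at least $2p_0$. Fix $A$ with $\P(\sup|\gamma|>A-1)\le p_0$.

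Choose small scales $\e_1>\dots>\e_n$ with $2M^2\e_{j+1}^2<\e_j^2$. At scale $\e_j$ take at least $\e_j^{-3}/3$ disjoint slabs with times in $[\frac14,\frac34]$. Each good slab comes with a detour $\gamma'$ and an interval $I$. If a point $z$ belongs to the intervals of two good slabs, these slabs are disjoint. Indeed, at a common time we would have
\[
\e_j^2/M\le|z-\gamma(t)|\le2M\e_k^2\qquad\text{with }k>j.
\]
Thus for each $z$, all the detours whose intervals contain $z$ can be made simultaneously.

Let $V_\delta(x)=\delta^{-1}V(x/\delta)$ and $G_\delta(z)=\cL^{V_\delta(\cdot-z)}(0,0;0,1)-\cL(0,0;0,1)\ge0$. On $\{\sup|\gamma|\le A-1\}$ we obtain
\[
\int_{-A}^AG_\delta(z)\,dz\ge\sum_{\text{good slabs}}\Big(\int\!\!\int_IV_\delta(\gamma'(t)-z)\,dz\,dt-|I|\big(\len(\gamma)-\len(\gamma')\big)\Big),
\]
where times and lengths refer to the slab. By \eqref{e:good} and scaling, a term at scale $\e_j$ has lower limit at least $\e_j^3/M$ as $\delta\to0$. Fatou's lemma gives $\liminf_{\delta\to0}\int_{-A}^A\E G_\delta\ge np_0/3M$. Since $n$ is arbitrary, $\sup_{|z|\le A}\E G_\delta(z)\to\infty$.

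Translate by $-z$, and join the endpoints to the axis by geodesics of unit duration. This has bounded expected cost, so $\E\cL^{V_\delta}(0,0;0,3)\to\infty$. By scaling, this expectation is $\delta^{1/2}\E\cL^V(0,0;0,3\delta^{-3/2})$. Hence $\E\cL^V(0,0;0,t)>0$ for some $t$.
\end{proof}

\section{ASEP with a Bottleneck}\label{s:asep}
Let $q_\kappa$ denote the nearest neighbour rates $q_\kappa(x,x+1)=1+\kappa$ and $q_\kappa(x+1,x)=\kappa+d(x)$. Their flux is $1-d$. In Sections \ref{s:asep} to \ref{s:gen} the slopes $\theta_\pm$ may depend on $w$, provided that they converge and that their limits satisfy the stated hypotheses.

\begin{proposition}\label{p:asep}
Fix $\kappa\ge0$. Under $q_\kappa$ and started from $\pi$, $\fh$ converges in law to $\fh^V$, uniformly on compact sets. Moreover, for each $T$, the variables
\[
\delta\sup_{t\le T,\,x\in\R}\big(\ell(x)-\delta|x|-\fh(t,x)\big)
\]
are tight, uniformly in $w$ and $\delta\in(0,1]$.
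\end{proposition}

Write the generator, speeded up by $2w^{3/2}$, as $L+\cV$. Here $L$ is homogeneous ASEP and $\cV$ performs the backward jumps of rate $d$. Let $P_u=e^{uL}$ and $K_u=e^{u\cV}$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{l:chain}
Consider $L$ or $L+\cV$ with any initial condition. There are variables $G_k$, $k\in\Z$, with $\P(G_k>y)\le Ce^{-y/C}$, such that
\[
\fh(t',x')\ge\fh(t,x)-G_{\lfloor x\rfloor}\big((t'-t)^{1/4}+w^{-1/8}\big)
\]
whenever $0\le t<t'\le T+1$ and $|x'-x|\le(t'-t)^{2/3}$.
\end{lemma}

\begin{lemma}\label{l:kick}
Suppose the rescaled initial profiles are equicontinuous on $[-1,1]$. Then $K_u$ adds $uV+o(1)$ to the rescaled profile, uniformly in space and in probability.
\end{lemma}

Lemma \ref{l:chain} bounds each value of $\fh$ from below by a value at a nearby earlier grid point, or by an initial value. It bounds it from above by a value at a nearby later grid point. So if the initial data converge locally uniformly, and the finite dimensional distributions at dyadic times converge to those of a continuous field, then the convergence is locally uniform. This applies in particular to Theorem \ref{t:ASEP}(i).

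\begin{proof}[Proof of Proposition \ref{p:asep}]
The last assertion follows from $\fh(t,x)\ge\fh(0,x)-CG_{\lfloor x\rfloor}$, a union bound for the $G_k$, and the maximal inequality for a random walk with drift. We prove the first assertion by comparing with the \emph{split dynamics} $K_\delta P_\delta K_\delta P_\delta\cdots$, where $\delta=2^{-n}$.

\emph{Step 1: the split dynamics.} Put $\|h-h'\|=w^{-1/2}\sup|h-h'|$. The distance between the split process and homogeneous ASEP has bounded exponential moments as $w\to\infty$, with bounds independent of $\delta$. The configuration of the latter lies between stationary configurations of densities $\rho_+$ and $\rho_-$. So the linear growth constants are tight. Theorem \ref{t:ASEP}(i) and Lemma \ref{l:kick}, applied alternately, show that the split process converges to
\[
\fh^{V,\delta}(t,y)=\sup_{\gamma(t)=y}\Big(\fh_0(\gamma(0))+\len(\gamma)+\delta\sum_{0\le i\delta<t}V(\gamma(i\delta))\Big).
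\]
Only paths within a bounded amount of the optimum for $V=0$ matter. By Theorem \ref{t:DL}(i), such paths ending in a compact set stay in a compact set and are uniformly $\frac12$-H\"older. Hence the Riemann sums converge, and $\fh^{V,\delta}\to\fh^V$ locally uniformly. The jumps of $\fh^{V,\delta}$ are $O(\delta)$, so $\fh^V$ is continuous.

\emph{Step 2: reduction to a commutator.} Let $Z=\sum_j\lambda_j\fh(t_j,x_j)$ with dyadic $t_j$. Add to the initial height an independent even integer $k$ with weights $e^{-|k|/\sqrt w}$. This multiplies $\E e^{iZ}$ by a factor with a nonzero limit. We have
\[
K_\delta P_\delta-e^{\delta(L+\cV)}=\int_0^\delta K_u(\cV P_u-P_u\cV)e^{(\delta-u)(L+\cV)}\,du .
\]
So the difference between the values of $\E e^{iZ}$ for the two dynamics is an integral, over a bounded time interval, of terms
\begin{equation}\label{e:comm}
\mu(\cV P_u-P_u\cV)\Psi,\qquad u\le\delta .
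\end{equation}
Here $\mu$ is the law of the split process after some steps and a further $K_u$, weighted by the phases collected so far. The function $\Psi$ is the expectation of the remaining phases. By monotonicity, $\Psi$ is $C$-Lipschitz for $\|\cdot\|$, and $|\cV\Psi|\le\cV\bar\Psi$. The function $\bar\Psi$ is the expectation of $\sum|\lambda_j|\fh(t_j,x_j)$ over the remaining indices; it is increasing and $C$-Lipschitz. The same statements hold for $P_u\Psi$.

\emph{Step 3: replacing $\cV$ by a difference quotient.} We claim that for $\nu\in\{\mu,\mu P_u\}$, any such $\Psi$ and $\e\le1$,
\begin{equation}\label{e:quot}
\big|\nu\cV\Psi-\e^{-1}\nu(K_\e-1)\Psi\big|\le C\e+o(1)\qquad(w\to\infty),
\end{equation}
with $C$ independent of $\delta$. By the light cone, it suffices to prove this on a ring $(-N,N]$, uniformly in large $N$.

Given the number of particles, the initial density with respect to counting measure is proportional to $\exp\big(\beta_w(h(0)-h(N))-|h(0)|/\sqrt w\big)$, where $\beta_w=O(w^{-1/2})$. The adjoint of $L$ is the reversed ASEP. The adjoint of $\cV$ is the reversed dynamics plus the potential $\cU=2w^{3/2}U$, which is $C$-Lipschitz by \eqref{e:U}.

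Let $f$ be the density of $\nu$, and $\bar f\ge|f|$ the density without phases. The reversed dynamics contracts $\|\cdot\|$, so the Feynman--Kac formula gives
\[
|f(h')-f(h)|\le\big(e^{C\|h-h'\|}-1\big)\bar f(h),
\]
and the same with $\bar f$ in place of $f$. In time $r\le1$ each clock of $\cV$ rings a Poisson number of times, with mean at most $Cr\sqrt w$. Thus the largest displacement $\zeta$ in that time, measured in $\|\cdot\|$, satisfies $\E e^{C\zeta}\le1+C'r+o(1)$. A second use of the Feynman--Kac formula gives
\[
|K_r^*f-f|\le(Cr+o(1))\,e^{2|\cU|}\bar f,\qquad e^{2|\cU|}\bar f\le C\,K_r^*\big(e^{3|\cU|}\bar f\big).
\]
Since $\cV\bar\Psi\ge0$, integrating the second bound over $r\in[0,1]$ yields
\[
\langle e^{2|\cU|}\bar f,\cV\bar\Psi\rangle\le C\langle e^{3|\cU|}\bar f,(K_1-1)\bar\Psi\rangle\le C\langle e^{3|\cU|}\bar f,1\rangle\le C .
\]
For the last inequality, $|\cU|$ is at most a constant times the oscillation of $\fh$ on $[-1,1]$, which has bounded exponential moments by the comparison in Step 1. The left side of \eqref{e:quot} is $\e^{-1}|\int_0^\e\langle K_r^*f-f,\cV\Psi\rangle\,dr|$, so the claim follows.

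\emph{Step 4: commutation.} By \eqref{e:quot}, the term \eqref{e:comm} is within $C\e+o(1)$ of $\e^{-1}\mu(K_\e P_u-P_uK_\e)\Psi$. Sample $h$ from $\mu$ without phases, obtain $h'$ from $h$ by $K_\e$, and run ASEP from both.

By Theorem \ref{t:ASEP}(i), the rescaled difference converges uniformly on $[0,\delta]\times[-1,1]$. At $(r,y)$ its limit lies between the values of $\e V$ at the maximizers of the two variational problems. By Theorem \ref{t:DL}(i) these are within $C'\sqrt\delta$ of $y$, with $C'$ tight uniformly in $\delta$, $u$ and the step.

Outside $[-1,1]$ the difference vanishes initially, so it is bounded by its values at $\pm1$, where $V=0$. Together with Lemma \ref{l:kick}, this couples the outcomes of $K_\e P_u$ and $P_uK_\e$ so that their distance tends to zero in probability, as $w\to\infty$ and then $\delta\to0$. Since $\Psi$ is bounded and Lipschitz, we conclude by letting $w\to\infty$, $\delta\to0$ and $\e\to0$ in this order.
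\end{proof}

\section{Analytic Dependence on the Rates}\label{s:an}
Let $S_x=L_{x,x+1}+L_{x+1,x}$ be stirring across a bond. For $u$ strictly between $x$ and $y$, let $M_{xuy}=L_{xy}-L_{xu}-L_{uy}$. Breaking each jump into unit steps gives
\begin{equation}\label{e:dec}
L_c=\sum_xb_c(x)L_{x,x+1}+\sum_xr_xS_x+\sum_{x,u,y}r_{xuy}M_{xuy}.
\end{equation}
The coefficients $r$ are local linear functions of $c$, and are nonnegative if $c\ge0$.

Fix the configuration away from $x,u,y$, and place one or two particles on these three sites. There are three states. The long jump takes state $1$ to state $3$, and the short jumps take $1$ to $2$ and $2$ to $3$. On these states, with counting measure,
\begin{equation}\label{e:tri}
\langle f,M_{xuy}g\rangle=(f_1-f_2)(g_3-g_2).
\end{equation}

Fix $T$ and put $s=2Tw^{3/2}$. Let $W_\pm=\int_0^sU_\pm(h(r,\cdot)+r/2)\,dr$. These are integrals of $\fh$ against positive measures on $[0,T]\times[-1,1]$ of mass at most $C_1T$, and $W_+-W_-=\int_0^sU\,dr$. We study vectors
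\begin{equation}\label{e:Y}
Y=\big(\fh(T,0),\ \fh(t_1,x_1),\dots,\fh(t_n,x_n),\ W_+,\ W_-,\ \xi\big),\qquad
\xi=\fh(T,0)\wedge\inf_{t\le T,\,|x|\le A_w}(\fh-H_w).
\end{equation}
The points $(t_j,x_j)\in[0,T]\times\R$ are fixed, while $A_w\in[0,\infty)$ and the continuous function $H_w$ are arbitrary. Set
\[
\beta_w=\frac12\log\frac{\rho_-(1-\rho_+)}{\rho_+(1-\rho_-)}=2(\rho_--\rho_+)+O(w^{-3/2}),\qquad\beta=\sqrt w\,\beta_w\to\frac{\theta_-+\theta_+}2 .
\]
Call $c$ \emph{$\kappa$-elliptic} if $c(x,x+1)\ge\kappa$ for all $x$, or if $c(x,y)\ge\kappa p(y-x)$ for all $x,y$.

\begin{proposition}\label{p:an}
Let $c,c'\ge0$ be $\kappa$-elliptic rates with flux $1-d$ and $\sup|c-c'|\le C_0$. Let $\chi\in C_c^\infty$. For the process started from $\pi$, the function $z\mapsto\E_{c+z(c'-c)}\chi(Y)$ extends analytically from $[0,1]$ to its complex neighbourhood of radius $\kappa/C$. It is bounded there by a constant $C_\chi$. Neither constant depends on $w,\kappa,A_w,H_w$, or on $c,c'$ except through $C_0$.
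\end{proposition}

\begin{proof}
Identify $h$ with $(\eta,h(0))$, and let $m=\pi\otimes\sum_{k\in2\Z}e^{-\beta_wk}\delta_k$. Every exchange $T_{xy}$, with its effect on $h(0)$, preserves $m$. For a local complex function $u\in L^2(m)$ this gives
\[
\mathrm{Re}\langle u,L_{xy}u\rangle=-\tfrac14\|T_{xy}u-u\|^2-\tfrac12\langle|u|^2,\eta(x)-\eta(y)\rangle .
\]
Put $\cD_c(u)=\frac14\sum c(x,y)\|T_{xy}u-u\|^2$. If $c$ has flux $b-d$ with $b$ constant, summation by parts yields
\begin{equation}\label{e:energy}
\mathrm{Re}\big\langle u,(L_c-\tfrac12U)u\big\rangle=-\cD_c(u)-\tfrac b2(\rho_--\rho_+)\|u\|^2 .
\end{equation}
Let $\cD(u)=\sum_x\|T_{x,x+1}u-u\|^2$. By irreducibility, a nearest neighbour exchange is a product of boundedly many allowed exchanges. So $\cD_c,\cD_{c'}\ge\kappa\cD/C$. The difference $c'-c$ has zero flux, so \eqref{e:dec} and \eqref{e:tri} give the sector bound
\[
|\langle u,(L_{c'}-L_c)u\rangle|\le C\cD(u).
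\]
Hence for complex $z$ within $\kappa/C$ of $[0,1]$, the operator $L^z=L_c+z(L_{c'}-L_c)$ satisfies
\[
\mathrm{Re}\big\langle u,(L^z-\tfrac12U)u\big\rangle\le-\tfrac12(\rho_--\rho_+)\|u\|^2 .
\]
Project orthogonally onto the functions of $h|_{[-N,N]}$. The compressed operator is bounded and satisfies the same inequality, so its semigroup has norm at most $e^{-(\rho_--\rho_+)r/2}$ at time $r$. For $z\in[0,1]$, the compression of $L^z$ generates the process with reservoirs outside $[-N,N]$, which converges locally to the process on $\Z$.

Start with $h(0)$ uniform on the even integers of $[0,\sqrt w]$. The initial density has squared norm at most $Cw^{-1/2}$. At microscopic time $r=2tw^{3/2}$, and for bounded $x$ and $A$,
\[
m\big(|\fh(t,x)-y|\le A\big)\le C\sqrt w\,e^{-\beta y+\beta_wr/2}\,\E_\pi e^{\beta_w(h(2wx)-h(0))}\le C\sqrt w\,e^{-\beta y+\beta_wr/2}.
\]
Let $F$ be a finite product of local functions of the state at times up to $r$, each of modulus at most one. Since $\beta_wr/4-(\rho_--\rho_+)r/2=O(1)$ for $t\le T$, multiplying the three norms gives
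\begin{equation}\label{e:basic}
\Big|\E_z\Big[F\,e^{-\frac12\int_0^rU}\,\ind\big(|\fh(t,x)-y|\le A\big)\Big]\Big|\le Ce^{-\beta y/2}.
\end{equation}
For complex $z$ the left side is defined by the semigroups, and is analytic. By Vitali's theorem, analyticity and \eqref{e:basic} persist as $N\to\infty$, and under almost sure limits of such $F$.

Write $Y=(Y',\xi)$. By the last remark we may take $F=F_0(h(0,0))\,e^{ik\cdot Y'}\ind(\xi\ge a)$ with $|F_0|\le1$. Fourier inversion in $Y'$ gives
\[
e^{(W_+-W_-)/2}\chi(Y)=\iint\hat g(k,a)\,e^{ik\cdot Y'}\ind(\xi\ge a)\,dk\,da,
\]
where $\hat g$ has compact support in $a$ and decays rapidly in $k$. Removing the random initial height shifts $a$ by at most one and inserts a phase; both are absorbed in $F_0$. Now apply \eqref{e:basic} with $(t,x,y)=(T,0,0)$, and with $A$ large enough to cover the support of $\chi$.
\end{proof}

\begin{lemma}\label{l:upper}
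Under $q_0$ and started from $\pi$, $\E e^{\lambda\fh(t,x)}$ is bounded in $w$, uniformly on compact sets of $(t,x)$, for every $0\le\lambda<(\theta_-+\theta_+)/4$.
\end{lemma}
\begin{proof}
Raising all the backward rates to $C/w$ raises the heights. The new rates have constant flux $b=1-C/w$, so \eqref{e:energy} holds with $U=0$. This change of $b$ costs a bounded factor in \eqref{e:basic}, which therefore gives $\P(|\fh(t,x)-y|\le1)\le Ce^{-\beta y/2}$.
\end{proof}

\section{Convergence for General Rates}\label{s:gen}
Set $C_*=8C_1$ and assume $\theta_-+\theta_+>C_*T$. Theorem \ref{t:limit} follows from the next proposition.

\begin{proposition}\label{p:transfer}
Suppose that, along a sequence $w\to\infty$, the law of $Y$ under $q_\kappa$ converges to the same probability measure $\mu$ for every $\kappa\ge0$. Then its law under $c_w$ also converges to $\mu$.
\end{proposition}

Call $c$ \emph{monotone} if $c(x,y)\ge c(x',y')$ whenever $x'\le x<y\le y'$ or $x'\ge x>y\ge y'$. The reversed rates $\hat c(x,y)=c(y,x)$ are then monotone too.

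\begin{lemma}\label{l:mono}
For monotone rates there is a coupling that preserves the order of height functions.
\end{lemma}
\begin{proof}
Give the particle at $x$ the label $(x+h(x))/2$, and the hole at $y$ the label $(y-h(y))/2$. A forward jump of particle $i$ to hole $j$ lowers $h$ by $2$ on the interval
\[
I_{ij}(h)=\{x:h(x)\ge\max(2i-x,\ x-2j+2)\}.
\]
By parity, this map on height functions preserves order. It is the identity when $I_{ij}(h)$ is empty.

If $h\le h'$ then $I_{ij}(h)\subset I_{ij}(h')$. So either the map fixes $h$, or its rate at $h$ is at least its rate at $h'$. We can therefore apply it to $h$ whenever it is applied to $h'$. Backward jumps are handled by replacing $h$ with $-h$.
\end{proof}

Adding a constant $k$ to $\fh$ adds a multiple $|\lambda|k$ to $\lambda\cdot Y$; this defines $|\lambda|$. By the choice of $C_*$ there is a nonempty open set $\mathcal O$ of vectors $\lambda$ with the following properties for all large $w$. All coordinates are positive, the coefficient $\lambda_-$ of $W_-$ exceeds $1$, and $|\lambda|$ is at most a constant smaller than $(\theta_-+\theta_+)/4$.

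\begin{lemma}\label{l:comp}
Let $c,c'$ be monotone rates with flux $1-d$. Suppose that $L_c-L_{c'}$ is a nonnegative combination of the operators $S_x$ and $M_{xuy}$. Then $\E_ce^{\lambda\cdot Y}\le\E_{c'}e^{\lambda\cdot Y}$ for $\lambda\in\mathcal O$.
\end{lemma}
\begin{proof}
Fill the sites $x\le-N$, empty the sites $x>N$, and condition on the number of particles in between. Normalize the heights so that $h(x)=x$ far to the left. Let $\Omega$ be the set of height functions obtainable by finitely many exchanges. Let $\Omega_N\subset\Omega$ consist of those that are full on $x\le-N$ and empty on $x>N$. This is a finite increasing set, since it is defined by $h(\pm N)$ being maximal. Kill the process when it leaves $\Omega_{N'}$. By the light cone and dominated convergence, as $N'\to\infty$ and then $N\to\infty$, it suffices to treat this finite system.

In this normalization the initial density is proportional to $e^{\beta_wh(0)}\ind_{\Omega_N}$. Subtracting the initial height in $Y$ multiplies it by $e^{-|\lambda|h(0)/\sqrt w}$. The product is still increasing, because $|\lambda|\le\beta$.

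Next write $e^{\lambda'\xi}=\int\lambda'e^{\lambda'a}\ind(\xi\ge a)\,da$, and approximate the event $\{\xi\ge a\}$ using finitely many times. We are left with a product of nonnegative increasing functions at finitely many times, together with the Feynman--Kac weight of the increasing potential $W=\lambda_+U_++\lambda_-U_-$.

Let $f_r$ be the density at time $r$ under $c$, weighted by the factors up to that time. Let $\Psi_r$ be the conditional expectation under $c'$ of the remaining factors. Extend both by zero to $\Omega$. By Lemma \ref{l:mono}, $\Psi_r$ is increasing. For counting measure on $\Omega$ we have $L_c^*=L_{\hat c}+U-1$, and
\[
U+W=(1+\lambda_+)U_++(\lambda_--1)U_-
\]
is increasing. So Lemma \ref{l:mono}, applied to $\hat c$, shows that $f_r$ is increasing as well.

In \eqref{e:tri}, the height function of state $2$ lies between the other two. Hence $\langle f_r,M_{xuy}\Psi_r\rangle\le0$, and clearly $\langle f_r,S_x\Psi_r\rangle\le0$. Therefore
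\[
\frac d{dr}\langle f_r,\Psi_r\rangle=\langle f_r,(L_c-L_{c'})\Psi_r\rangle\le0 .
\]
The pairing does not change at the times of the factors. It equals the expectation under $c'$ at $r=0$, and the expectation under $c$ at $r=s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:transfer}]
Let $\bar c(x,y)=q_0(x,y)+(R+1-|x-y|)_+$ and $c^z=(1-z)\bar c+zc_w$. All these rates have flux $1-d$. There is $z_0>0$, independent of $w$, such that for $z\le z_0$ the rates $c^z$ are monotone and $c^z(x+1,x)\ge d(x)$.

Fix such a $z$. Applying \eqref{e:dec} to $c^z$ with the backward rates $d$ removed shows that $L_{c^z}-L_{q_0}$ is a nonnegative combination of the $S_x$ and $M_{xuy}$. Let $c^{z,\kappa}$ be $c^z$ with stirring of rate $\kappa$ added on every bond. Lemma \ref{l:comp} gives
\begin{equation}\label{e:sand}
\E_{c^{z,\kappa}}e^{\lambda\cdot Y}\le\E_{c^z}e^{\lambda\cdot Y}\le\E_{q_0}e^{\lambda\cdot Y},\qquad\lambda\in\mathcal O .
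\end{equation}
The right side converges to $\int e^{\lambda\cdot y}d\mu$. Uniform integrability here follows from Lemma \ref{l:upper}, Jensen's inequality and $\xi\le\fh(T,0)$.

For the left side, $c^{z,\kappa}$ and $q_\kappa$ are $\kappa$-elliptic, and their difference is bounded independently of $\kappa$. Proposition \ref{p:an} and Cauchy's estimate give, for large $\kappa$,
\[
\big|\E_{c^{z,\kappa}}\chi(Y)-\E_{q_\kappa}\chi(Y)\big|\le C_\chi/\kappa .
\]
Take $0\le\chi(y)\le e^{\lambda\cdot y}$. Let $w\to\infty$, then $\kappa\to\infty$, and then let $\chi$ increase to $e^{\lambda\cdot y}$. This shows that the middle term of \eqref{e:sand} converges to $\int e^{\lambda\cdot y}d\mu$.

Convergence of Laplace transforms on an open set implies weak convergence of the tilted laws. Hence $\E_{c^z}\chi(Y)\to\int\chi\,d\mu$ for all $\chi\in C_c^\infty$ and $z\in[0,z_0]$. Finally, $\bar c$ and $c_w$ are $\frac12$-elliptic. By Proposition \ref{p:an}, the functions $z\mapsto\E_{c^z}\chi(Y)$ are uniformly bounded and analytic on a fixed neighbourhood of $[0,1]$. Vitali's theorem gives the same limit at $z=1$.
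\end{proof}

\begin{proof}[Proof of Theorem \ref{t:limit}]
Every sequence of widths has a subsequence along which the measures defining $W_\pm$ converge weakly. Take $A_w$ and $H_w$ independent of $w$. By Proposition \ref{p:asep}, the hypothesis of Proposition \ref{p:transfer} holds, and $\mu$ is the law of the corresponding functionals of $\fh^V$.
\end{proof}

\begin{corollary}\label{c:inf}
In the setting of Theorem \ref{t:limit} the following hold.
\begin{enumerate}
\item[(i)] For $\omega,A\ge0$, the variable $\inf_{t\le T,|x|\le A}(\fh(t,x)+\omega(T-t))$ converges in law to the same functional of $\fh^V$.
\item[(ii)] For each compact set of slopes with $\theta_-+\theta_+>C_*T$ there is $A$ such that, for all large $w$ and all $\delta\in(0,1]$,
\[
\P\big(\fh(t,x)\ge\ell(x)-\delta|x|-A/\delta\ \text{ for all }t\le T,\ x\in\R\big)\ge\tfrac12 .
\]
\end{enumerate}
\end{corollary}
\begin{proof}
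Part (i) is the convergence of $\xi$ in the preceding proof. If (ii) fails, it fails along a sequence with $w,A\to\infty$ and converging slopes, and already when $x$ is restricted to some finite range $|x|\le A_w$. Take $H_w=\ell(x)-\delta|x|-A/2\delta$.

Under each $q_\kappa$, Proposition \ref{p:asep} shows that $\xi=\fh(T,0)$ with probability tending to one. Proposition \ref{p:transfer} then shows that $\xi$ is tight under $c_w$ along a subsequence. But $\xi\le-A/2$ with probability at least $\frac12$, a contradiction.
\end{proof}

\section{From the Scaling Limit to the Current}\label{s:cur}
We need to compare height functions whose difference is not of the form in Lemma \ref{l:cone}. The next lemma is a quantitative form of the macroscopic stability of Bramson and Mountford \cite{BM}; for related estimates see \cite{ACH2,DZ}. It is proved in the Appendix.

\begin{lemma}\label{l:max}
Let $I$ be $\Z$ or a half-line. Consider two processes with rates between $p/2$ and $2p$, which share all clocks with an endpoint in $I$. Suppose their configurations differ initially at $N$ sites of $I$. Then
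\[
\inf_{[0,s]\times I}(h'-h)\ \ge\ \inf_{(\{0\}\times I)\,\cup\,([0,s]\times\partial I)}(h'-h)-\Xi,\qquad\|\Xi\|_2\le C\log(2+N+s).
\]
If $I=\Z$, then $\|\Xi\|_2\le C\log(2+N)$, uniformly in $s$.
\end{lemma}
To compare two processes on a finite window for a finite time, we first make their configurations equal outside the light cone of the window. So the lemma applies there with $N$ of the order of the width of that cone.

Convergence in law does not exclude rare large losses of height, which could cancel the gain from pinning. We rule these out first.

\begin{lemma}\label{l:ui}
In the setting of Theorem \ref{t:limit}, $\inf_{[0,T]\times[-1,1]}\fh$ is bounded in $L^2$ as $w\to\infty$.
\end{lemma}
\begin{proof}
The infimum is nonpositive, so we need a lower bound. Put $\delta_k=(k+1)^{-2}$ and $\ell_k(x)=\ell(x)-2|x|\sum_{j<k}\delta_j$. These slopes lie in a compact set; take $A$ from Corollary \ref{c:inf}(ii). Let $\fg_k$ be independent rescaled tent profiles with means $\ell_k$. Then
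\[
Z_k=\sup_x\big(|\fg_k(x)-\ell_k(x)|-\delta_k|x|\big)
\]
satisfies $\|Z_k\|_2\le C/\delta_k$. Set $a_0=\tau_0=0$ and $a_{k+1}=a_k-A/\delta_k-1-Z_k-Z_{k+1}$.

Let $\fh_k$ start at time $\tau_k$ from $a_k+\fg_k$, using the same clocks as $\fh=\fh_{k=0}$. Let $\tau_{k+1}$ be the first time at which $\fh_k$ is somewhere below $a_k+\ell_k-\delta_k|x|-A/\delta_k$. At that time it is below this barrier by at most $1+Z_k$. So $\fh_k\ge\fh_{k+1}$ at time $\tau_{k+1}$.

By Lemma \ref{l:max}, $\fh_k\ge\fh_{k+1}-\Xi_k$ on $[\tau_{k+1},\tau_{k+1}+T]\times[-1,1]$. Given the past, $\Xi_k$ has $L^2$ norm $O(w^{-1/2}\log w)$. Consequently
\[
-\inf_{[0,T]\times[-1,1]}\fh\le\sum_{k\ge0}\ind(\tau_k\le T)\big(C/\delta_k+2Z_k\big)+\sum_{k\ge0}\ind(\tau_{k+1}\le T)\,\Xi_k .
\]
Corollary \ref{c:inf}(ii) and the strong Markov property give $\P(\tau_k\le T)\le2^{-k}$, and this event is independent of $Z_k$. The right side is therefore bounded in $L^2$.
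\end{proof}

\begin{proposition}\label{p:tent}
Let $0<\Lambda'<\Lambda(V)$. There are $T$ and $\theta\ge2\sqrt{\Lambda'}$ with the following property. For all large $w$, the process with rates $c_w$ started from the tent with $\theta_\pm=\theta$ satisfies
\[
\E h(ns,0)\ge ns\Big(-\frac12+\frac{\Lambda'}{2w}\Big)\qquad\text{for all }n\ge1,\quad s=2Tw^{3/2}.
\]
\end{proposition}
\begin{proof}
\emph{Restarting.} Let $\eta^-$ and $\eta^+$ be stationary processes with kernel $p$ and densities $\rho_-$ and $\rho_+$, started independently. The process $\eta^-$ uses the clocks of the bottleneck process for jumps inside $(-\infty,-w)$, and $\eta^+$ uses them for jumps inside $(w,\infty)$. All their other clocks are independent. Thus $\eta^-$ and $\eta^+$ are independent. At every fixed time, the configuration equal to $\eta^-$ on $x\le0$ and to $\eta^+$ on $x>0$ has law $\pi$.

Let $h^n$ be the bottleneck process started from this configuration at time $ns$, with height $0$ at the origin. Put
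\[
X_n=\min_x\big(h^n-h^{n+1}\big)\big((n+1)s,x\big).
\]
The $X_n$ are identically distributed. At time $(n+1)s$ the two configurations differ at $O(s)$ sites in expectation, by the light cone. Lemma \ref{l:max} with $I=\Z$ gives $h^n\ge h^{n+1}+X_n-\Xi_n$ at all later times, with $\E\Xi_n\le C\log w$. Summing,
\[
\E h^0(ns,0)\ge n(\E X_0-C\log w).
\]
It remains to arrange that $\mathcal X=w^{-1/2}(X_0+s/2)$ satisfies $\liminf_w\E\mathcal X>\Lambda'T$.

\emph{One round.} Let $\fh,\fh^\pm$ be the rescaled heights of $h^0$ and $\eta^\pm$. Let $\fg$ be the rescaled initial profile of $h^1$, normalized by $\fg(0)=0$. With $\omega=\theta^2/32$, define
\[
\xi^0=\inf_{t\le T,\,|x|\le1}\big(\fh(t,x)+\omega(T-t)\big),\qquad
\xi^\pm=\inf_{t\le T}\big(\fh^\pm(T,\pm1)-\fh^\pm(t,\pm1)-\omega(T-t)\big)\le0 .
\]
For $x\le-1$, Lemma \ref{l:max} on a half-line gives
\[
(\fh-\fh^-)(T,x)\ge\inf_{t\le T}(\fh-\fh^-)(t,-1)-o(1),
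\]
with an error tending to zero in $L^1$. Also $\fg(x)=\fh^-(T,x)-\fh^-(T,-1)+\fg(-1)$. So $\fh(T,x)-\fg(x)\ge\xi^0+\xi^--\sup\fg-o(1)$. The case $x\ge1$ is symmetric, and $\fh(T,x)\ge\xi^0$ for $|x|\le1$. Hence
\begin{equation}\label{e:round}
\mathcal X\ge\xi^0+\xi^-+\xi^+-\sup\fg-o(1),\qquad\E\sup\fg\le C/\theta .
\end{equation}
We now let $w\to\infty$ and then $\theta\to\infty$, with $T>2$ fixed. By Corollary \ref{c:inf}(i) and Lemma \ref{l:ui}, lower bounds for the expectations may be computed in the scaling limit.

\emph{The term $\xi^0$.} For $t\ge T-1$ we have
\[
\fh^V(t,x)\ge\cL^V(0,0;0,T-2)+\cL(0,T-2;x,t).
\]
For $t\le T-1$ and $|x|\le1$ we have
\[
\fh^V(t,x)+\omega(T-t)\ge\omega-\theta+B(x)+\cL(x,0;x,t),
\]
and $\omega-\theta\to\infty$. By Theorem \ref{t:DL}(i), the iterated lower limit of $\E\xi^0$ is at least $\E\cL^V(0,0;0,T-2)-C$, with $C$ independent of $T$.

\emph{The terms $\xi^\pm$.} Reverse time in $\eta^\pm$ and exchange particles with holes. This gives a stationary process with the same kernel $p$. So $\xi^\pm$ has the law of $\inf_{t\le T}(\tilde\fh(t,0)-\omega t)$, for a stationary height function $\tilde\fh$ of slope $\pm\theta$.

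Consider the slope $\theta$; the other case is symmetric. By Lemma \ref{l:cone}, $\tilde\fh$ dominates the homogeneous process started from the tent with $(\theta_-,\theta_+)=(\theta,-\theta/2)$. Theorem \ref{t:limit} applies to the latter with $d\equiv0$. Choosing $x=\theta t/4$ in its variational formula bounds the limiting infimum from below by
\[
\inf_{t\le T}\Big(\frac{\theta^2t}{32}+B(\theta t/4)+\Big[\cL(\theta t/4,0;0,t)+\frac{\theta^2t}{16}\Big]\Big).
\]
By Theorem \ref{t:DL}(i), the bracket is at least $-C_T\,\mathcal C\,t^{1/4}\log^2\theta$. So this infimum tends to zero in $L^1$ as $\theta\to\infty$.

Finally choose $T$ so large that $\E\cL^V(0,0;0,T-2)-C>\Lambda'T+1$, and then choose $\theta$ large in \eqref{e:round}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Proposition \ref{p:pin}, $\Lambda(V)>0$. Fix $\Lambda',T,\theta$ and a large $w$ as in Proposition \ref{p:tent}. Put
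\[
v=-2J_w,\qquad v'=-\frac12+\frac{\Lambda'}{2w},\qquad\alpha=\frac\theta{2\sqrt w}<1 .
\]
We must show that $v\ge v'$. Suppose not. Since $\theta^2\ge4\Lambda'$, we then have $v+\frac12\le\alpha^2/2$.

Let $h$ start from the step initial condition. We claim that as $t\to\infty$,
\begin{equation}\label{e:cone}
h(t,x)\ge vt-\alpha|x|-o(t)\qquad\text{uniformly for }|x|\le\alpha t,
\end{equation}
in probability. As $h$ is $1$-Lipschitz in space, it suffices to fix the ratio $x/t$, say positive. Let $u=x/\alpha$ and $\e>0$. Then $h(t-u,\e t)\ge v(t-u)-\e t-o(t)$.

Divide the segment from $(t-u,\e t)$ to $(t,x+\e t)$ into a fixed number of pieces, so short that their light cones avoid the bottleneck. Restart from a wedge on each piece, and apply Lemma \ref{l:cone} and \eqref{e:hydro}. This gives
\[
h(t,x)\ge v(t-u)-\frac{1+\alpha^2}2\,u-2\e t-o(t)\ge vt-\alpha^2u-2\e t-o(t),
\]
which proves \eqref{e:cone}.

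A sample from the tent measure has height $-\alpha|x|+o(t)$ on $|x|\le\alpha t$. So on this range, $h(t,\cdot)$ dominates an independent sample raised by $vt-o(t)$. Let $t'$ be a multiple of $s$ with $t'\sim\alpha t/C$, so that the light cone of $(t+t',0)$ stays within the range. Lemma \ref{l:max} and Proposition \ref{p:tent} give
\[
\E h(t+t',0)\ge vt+v't'-o(t).
\]
The errors are $o(t)$ in $L^1$, because all the heights involved are $O(t)$ in $L^2$. The left side is $v(t+t')+o(t)$, so $v\ge v'$, a contradiction. Thus $J_w\le\frac14-\Lambda'/4w$ for all large $w$, and $\Lambda'<\Lambda(V)$ was arbitrary.
\end{proof}

\appendix
\section{Proofs of the Technical Lemmas}

\begin{proof}[Proof of Lemma \ref{l:chain}]
The jumps of $\cV$ only raise heights. So the increment of $\fh$ between two space-time points is at least that of homogeneous ASEP started from a wedge at the first point.

Consider the grids $8^{-j}\Z\times4^{-j}\Z$ with $j\ge0$ and $8^{-j}\ge w^{-5/4}$. A \emph{link of level $j$} joins two points of the $j$th grid whose times differ by between $1$ and $C$ grid units, and whose positions differ by at most $C$ units. There are $O(32^j)$ such links within bounded distance of $[0,T+1]\times[k,k+1]$. By Theorem \ref{t:ASEP}(ii) and a union bound, outside probability $Ce^{-y/C}$ every link of level $j$ loses at most $(y+Cj+C)2^{-j}$.

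Two points as in the statement can be joined by a time-ordered chain with a bounded number of links of each level $j$ such that $8^{-j}\le t'-t$. Two end pieces remain, of microscopic extent $O(w^{1/4})$. The links lose at most $C(1+y)(t'-t)^{1/4}$ in total. By Poisson bounds on the number of rings, the end pieces lose at most $C(1+y)w^{-1/4}$, outside probability $Ce^{-y/C}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:kick}]
Fix a site $x$ in the bottleneck. During $K_u$ its light cone has width $O(\sqrt w)$. On this cone the initial height is constant up to $o(\sqrt w)$, and the expected number of rings of each clock is $n=2uV(x/2w)\sqrt w+o(\sqrt w)$.

The dynamics is monotone in the initial height and in the rates. So, up to $o(\sqrt w)$, the increase at $x$ lies between those of two stationary backward TASEPs of density $\frac12$ run for times $n\pm o(\sqrt w)$. These increases are within $\e\sqrt w$ of $n/2$, outside a probability exponentially small in $\sqrt w$, because a tagged particle moves as a Poisson process \cite{Lig99}. A union bound over the $O(w)$ sites completes the proof.
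\end{proof}

\begin{proof}[Proof of Lemma \ref{l:max}]
Let $D=(h'-h)/2$, normalized so that its initial minimum on $I$ is $0$. Fix integers $j\ge0$ and $k\ge2$. Let $\tau$ be the minimum of $s$, the first time that $D<-j$ on $\partial I$, and the first time that $\min_ID\le-j-k$.

A discrepancy at $x$, where $x-1,x\in I$, has sign $D(x)-D(x-1)$ and \emph{level} $l=\min(D(x-1),D(x))$. Give it the weight $\exp\big(\lambda\min((-j-l)_+,k)\big)$, with $\lambda\le1$ to be chosen. Let $\Phi_t$ be the total weight, so that $\Phi_0\le N$.

Choose $R_0>R$ so that any two sites within distance $R$ are joined, in one direction or the other, by a self-avoiding path of allowed jumps that stays within $R_0$ of both. Call a discrepancy \emph{exposed} if it is farther than $2R_0$ from $\partial I$ and there is one of opposite sign within distance $R$. Let $Q_t$ be the weight of the exposed discrepancies, and let $\mathcal A$ be the expected weight annihilated by time $\tau$.

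Before $\tau$, a ring within $3R_0$ of $\partial I$ changes $\Phi$ by at most $C$. Consider any other ring. If the interval of the jump does not contain both signs, then $D$ stays monotone across it, and the multiset of levels does not change. Otherwise each surviving level changes by at most $R+1$, and a pair may be annihilated. Therefore
\begin{equation}\label{e:A1}
\E\Phi_\tau+\mathcal A\le N+Cs+C\lambda\,\E\int_0^\tau Q_t\,dt .
\end{equation}

Conversely, suppose a discrepancy at $x$ is exposed at time $t<\tau$, and take a path of allowed jumps between it and a nearby one of opposite sign. A bounded sequence of rings along this path pushes all its particles to its end, in both configurations. They are then ordered on the path, so an annihilation has occurred. With probability at least $1/C$, these are exactly the rings in $[t,t+1]$ whose jump intervals meet $[x-R_0,x+R_0]$.

On that event, either a comparable weight is annihilated near $x$ during $[t,(t+1)\wedge\tau]$, or $\tau\le t+1$ and a comparable weight is present near $x$ at time $\tau$. Each such weight is charged by a bounded number of sites, during at most one unit of time. Hence
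\begin{equation}\label{e:A2}
\E\int_0^\tau Q_t\,dt\le C(\mathcal A+\E\Phi_\tau).
\end{equation}

All the terms are finite, since the weights are bounded. For small $\lambda$, \eqref{e:A1} and \eqref{e:A2} give $\E\Phi_\tau\le C(N+s)$. If $\min_ID$ reaches $-j-k$ while $D\ge-j$ on $\partial I$, then $\Phi_\tau\ge e^{\lambda k}$. So this event has probability at most $C(N+s)e^{-\lambda k}$.

The boundary value stays above $-Cs-k$ outside probability $e^{-k}$. Summing over $j\le Cs+k$ proves the first assertion. When $I=\Z$ we need only $j=0$, and the term $Cs$ is absent from \eqref{e:A1}. This proves the second.
\end{proof}

\end{document}
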